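\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=red,citecolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lN}{\mathtt{N}}
\newcommand{\lT}{\mathtt{T}}
\newcommand{\lR}{\mathtt{R}}
\newcommand{\lP}{\mathtt{P}}
\newcommand{\lC}{\mathtt{C}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par\smallskip}

\title{Every Ergodic System of Finite Entropy is an SRB Volume Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed connected Riemannian manifold of dimension at least six, with normalized volume $m$. We prove that every aperiodic ergodic automorphism of finite entropy is isomorphic to $(M,f,\mu)$, where $f\in\mathrm{Diff}^\infty(M)$, $\mu$ is an SRB measure, and $m\circ f^{-n}\to\mu$. Moreover, $\mu$ attracts every absolutely continuous probability measure and its basin has full volume. For such systems this solves the extended smooth realization problem of Ben Ovadia and Rodriguez-Hertz.
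\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Which measure preserving systems occur in smooth dynamics? Von Neumann's smooth realization problem asks for a model given by a diffeomorphism of a closed manifold and an invariant volume. A system with such a model has finite entropy. Many particular systems have been realized, by constructions adapted to them; see for instance \cite{AK,Katok,FW}.

For a dissipative diffeomorphism the role of the invariant volume is taken by SRB measures. We call an ergodic measure $\mu$ \emph{SRB} if it satisfies the entropy formula $h_\mu(f)=\sum\chi^+(\mu)$, the sum being over the positive Lyapunov exponents. When there is a positive exponent, this is equivalent to the absolute continuity of the conditional measures on unstable leaves \cite{LY}. As in \cite{BORH}, we allow the case where both sides vanish.

Ben Ovadia and Rodriguez-Hertz \cite[\textsection1.1]{BORH} posed the dissipative version of von Neumann's problem: \emph{which systems are isomorphic to some $(M,f,\mu)$ with $\mu=\lim_n m\circ f^{-n}$, where $m$ is the Riemannian volume?} They proved that the limit is SRB when the convergence is exponentially fast. They also considered the stronger property
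\begin{equation}\label{volmix}
\int g\circ f^n\cdot\varphi\,dm\xrightarrow[n\to\infty]{}\int g\,d\mu\int\varphi\,dm .
\end{equation}
If \eqref{volmix} holds at an exponential rate for H\"older functions and $\mu$ is not a point mass, then $\mu$ is Bernoulli. This was proved by Dolgopyat, Kanigowski, and Rodriguez-Hertz \cite{DKRH} when $\mu$ is smooth, and by Maldonado \cite{Mal} in general. It is natural to ask how much of this rigidity comes from the rate, and how much from being SRB or being a limit of the volume.

Two kinds of earlier results are close to ours. If $\mu$ is only required to be invariant, then finite entropy suffices: by Krieger's theorem \cite{Kri} every ergodic system of finite entropy lives on a horseshoe (see also \cite{LT}). Furthermore, near suitable homoclinic tangencies one can create wandering domains which follow prescribed itineraries of a horseshoe, and so make such measures physical; see \cite{CV,BB,KNS}. However, non-atomic measures on a horseshoe are not SRB. In fact no hyperbolic measure can give a general SRB model, because an ergodic hyperbolic SRB measure is Bernoulli up to a finite period \cite{Led}.

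\subsection{Main results}\label{mainResults}
We show that without a rate, finite entropy is the only restriction, even if one asks for the SRB property, for \eqref{volmix}, and for a basin of full volume all at once.

\begin{theorem}\label{main}
Let $M$ be a closed connected Riemannian manifold with $\dim M\geq6$ and normalized volume $m$. Let $(X,T,\nu)$ be an ergodic automorphism of a non-atomic standard probability space, with $h_\nu(T)<\infty$. Then there exist $f\in\mathrm{Diff}^\infty(M)$ and an $f$-invariant Borel probability $\mu$ such that:
\begin{enumerate}
\item $(M,f,\mu)$ is isomorphic to $(X,T,\nu)$.
\item $\mu$ is an SRB measure. It has exactly one positive exponent if $h_\nu(T)>0$, and none otherwise.
\item $\frac1n\sum_{j<n}\delta_{f^j(q)}\to\mu$ for $m$-a.e.\ $q\in M$.
\item $m'\circ f^{-n}\to\mu$ for every probability $m'\ll m$. Equivalently, \eqref{volmix} holds for all $g\in C(M)$ and $\varphi\in L^1(m)$.
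\end{enumerate}
\end{theorem}

Together with Ruelle's inequality this answers the question above.

\begin{cor}
For an aperiodic ergodic automorphism the following are equivalent: it has finite entropy; it is isomorphic to the limit of the pushed volume under a $C^1$ diffeomorphism of a closed manifold; it is isomorphic to an SRB measure which is the limit of the pushed volume under a $C^\infty$ diffeomorphism of a closed manifold.
\end{cor}

For example, the limit in \eqref{volmix} can be an odometer, a Gaussian system of zero entropy, or any $K$-automorphism of finite entropy. It can also be Ornstein's counterexample to Pinsker's conjecture \cite{Orn73}. Our measures are singular with respect to $m$, so the theorem says nothing about the volume preserving problem. We make no claim that dimension six is optimal.

\medskip
The paper is organized as follows:
\begin{enumerate}
\item In \textsection\ref{programs} we describe $(X,T,\nu)$ as the output of a stack machine which consumes fair random bits at a rate of exactly $h_\nu(T)$. This section is pure ergodic theory.
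\item In \textsection\ref{smooth} we implement the machine as the return map of a $C^\infty$ flow.
\item In \textsection\ref{srb} we correct the timing of the flow, define $f$, and prove (1) and (2).
\item In \textsection\ref{volume} we prove (3) and (4).
\end{enumerate}

The main external tool is Austin's weak Pinsker theorem \cite{Austin}. We also use Elias's extraction of fair bits \cite{Elias}, Moore's idea of storing a stack in the digits of a real coordinate \cite{Moore}, and the way a saddle cuts a cross-section in the geometric Lorenz flow \cite{GW}. The open set of orbits which converge to $\mu$ is a wandering domain in the spirit of \cite{CV}.

The key idea is the following. The entropy formula allows no waste: all expansion must be paid for by entropy. Our machine expands short descriptions of orbit segments into longer ones by calling procedures. It pushes as many letters as it pops, so the stack has exponent zero, and only the stream of random bits is expanded on average. The weak Pinsker theorem lets us move all the entropy into this stream, level by level. At high levels a procedure then reads very few symbols compared with the time it controls. This is what allows infinitely many procedures to be stored in a single $C^\infty$ function.

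\tableofcontents

\section{Programs for an ergodic system}\label{programs}

Fix $(X,T,\nu)$ as in Theorem \ref{main} and write $h=h_\nu(T)$. Entropies, Lyapunov exponents and $\log$ are taken to base $2$.

\subsection{A stack machine}\label{machine}
The machine holds an input stream of bits and a stack of \emph{letters} from $\{\lN,\lT,\lR,\lP,\mathtt0,\mathtt1,\lC\}$. Words are written from the top of the stack down. In a \emph{run step} the machine pops the top letter. The letters $\lN,\mathtt0,\mathtt1$ have no further effect. Neither has $\lT$, which we call a \emph{tick}; ticks will count the time of $T$. The letter $\lR$ \emph{reads} and removes the first bit of the stream. The letter $\lP$ puts $01$ in front of the stream. The letter $\lC$ calls a procedure.

\begin{definition}
A \emph{procedure} consists of a \emph{name}, which is a word in $\mathtt0,\mathtt1$, of integers $e\geq0$ and $\omega,L\geq1$, and of a word $B(\zeta)$, called a \emph{body}, for each $\zeta\in\{0,1\}^e$. We require
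\begin{equation}\label{padding}
\omega+|B(\zeta)|+1<4L\qquad\text{for all }\zeta .
\end{equation}
Its \emph{call word} is $\lN^L\,\mathrm{name}\,\lR^e\,\lC$, and its \emph{size} is $A=|\mathrm{name}|+e+2$. Distinct procedures have distinct names.
\end{definition}

When the machine pops the last letter of a call word, having just read $\zeta$, it \emph{loads} $B(\zeta)$. That is, it makes $\omega$ \emph{wait} steps, pushes the letters of $B(\zeta)$ one at a time from last to first, and makes one \emph{end} step. Then it resumes running. Each step is recorded by a symbol: the popped letter (with $\lR_0$ or $\lR_1$ for a read), or wait, push of a given letter, or end. The sequence of symbols is the \emph{trace}.

A \emph{program} is a concatenation of call words and letters $\lN,\lT,\lR,\lP$. All bodies will be programs. A \emph{command} is a program $c$ whose execution, on every input, is finite, contains no $\lP$ and ends with a tick, and for which the number of ticks $n(c)$ and the number of reads $b(c)$ do not depend on the input. We write $t(c)$ for the mean number of steps on a fair random input.

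\subsection{Representations and their compression}
We identify the orbit of $x\in X$ with $\Z$. All objects attached to orbits are measurable and equivariant. The \emph{rate} of a quantity distributed along orbits is its almost sure average per point of $\Z$.

\begin{definition}
A \emph{representation} is a partition of a.e.\ orbit into intervals $J$, called \emph{blocks}, each carrying a command $c_J$ with $n(c_J)=|J|$ and a word $\zeta_J\in\{0,1\}^{b(c_J)}$. Only finitely many commands may be used. If $\F$ is the factor generated by the blocks and their commands, we require:
\begin{enumerate}[label=(R\arabic*)]
\item conditionally on $\F$, the bits of all the words $\zeta_J$ are independent and fair;
\item $\F$ and these bits generate the $\sigma$-algebra of $X$;
\item $\F$ is non-atomic.
\end{enumerate}
\end{definition}

Let $\bar c,\bar b,\bar t$ be the rates of $|c_J|$, $b(c_J)$, $t(c_J)$. By (R1) and (R2),
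\begin{equation}\label{entropySplit}
h=h(\F)+\bar b .
\end{equation}
Executing each $c_J$ on the input $\zeta_J$ gives a two-sided trace whose ticks are indexed by $\Z$. Let $W(x)$ be the part of this trace after tick $-1$, up to and including tick $0$. Then $\int|W|\,d\nu=\bar t$.

There is an initial representation with $\bar b=0$. Take a finite generator \cite{Kri}, let the blocks be single points, and give a point in the $i$-th atom the command $\lN^i\lT$.

\begin{prop}[Compression]\label{compression}
Given a representation, an integer $k\geq1$ and $\epsilon>0$, put $\delta=h(\F)+4^{-k}$. There is another representation, denoted by primes, such that
\[
h(\F')\leq4^{-k},\qquad \nu(W'\neq W)\leq\epsilon,\qquad \bar c'\leq\tfrac12\bar c+3k\delta,\qquad \bar t'\leq\bar t+2\bar c+7k\delta .
\]
Its commands are the call words of new procedures. These satisfy $\omega=kA$, their names begin with $\mathtt1^k\mathtt0$, and their bodies are concatenations of old commands and letters $\lR,\lT$.
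\end{prop}

\begin{proof}
We choose a small $\eta>0$, and later a large $n$.

\step{1}{Splitting off the entropy.}
By Austin's theorem \cite{Austin}, every ergodic automorphism is the direct product of a Bernoulli shift and a system of arbitrarily small entropy. So $\F$ is generated by a factor $\cS$ with $h(\cS)<\frac12 4^{-k}$ and a finite valued i.i.d.\ process $Y$ independent of $\cS$. We may take $\cS$ non-atomic. Indeed, if $h(\F)=0$ let $\cS=\F$, and otherwise move a small Bernoulli direct factor of $Y$ into $\cS$, using \cite{Orn70}. An aperiodic ergodic system of finite entropy has finite generators whose entropy is arbitrarily close to that of the system \cite{Denker}. Let $\alpha$ be such a generator of $\cS$, with $H(\alpha)<\frac124^{-k}$.

By the multiple Rokhlin lemma \cite{Alpern}, there is an $\cS$-measurable partition of orbits into intervals $J$ of length $n$ or $n+1$. These are the new blocks. As $\cS$ is non-atomic, we can choose $\cS$-measurable integers $\beta_J\geq0$ with $|\beta_J-\bar b|J||\leq1$ whose rate is exactly $\bar b$.

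\step{2}{Guessing the old blocks inside a new one.}
Whether an old block starts at time $0$, and with which command, is $\F$-measurable. So it can be guessed, with arbitrarily small probability of error, by a function of $(\alpha,Y)$ on a finite window around $0$. Fix such a function before choosing $n$.

Apply it at every time of $J$ whose window lies in $J$. This proposes a list of intervals with commands. Discard those which meet another proposed interval, or are not contained in $J\setminus\{\max J\}$. Then discard the last remaining ones until $\sum b(c)\leq\beta_J$. We call the intervals that remain \emph{children}. They depend only on $(|J|,\alpha|_J,\beta_J,Y|_J)$. Call this datum \emph{good} if the children cover all but $\eta n$ points of $J$ and
\[
\beta_J-\sum b(c)\leq\eta n,\qquad \sum|c|\leq(\bar c+\eta)|J|,\qquad\sum t(c)\leq(\bar t+\eta)|J| .
\]
If the datum is bad, we discard all the children. A child is \emph{correct} if it is an old block with the same command.

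If the guess is accurate enough and $n$ is large, then all but a fraction $\eta$ of the new blocks are good, and the correct children cover a set of density at least $1-\eta$. This follows from the ergodic theorem, applied to the errors of the guess and to the finitely many types of old blocks. The last discarding is harmless. It removes nothing if $\bar b=0$. If $\bar b>0$, then in most $J$ the excess of bits is an arbitrarily small fraction of $n$, while a final segment of length $\eta'n$ carries about $\bar b\eta'n$ bits, for any fixed $\eta'>0$.

Associate with the datum the following program. Go through $J$ from left to right, writing the command of each child, and writing $\lT$ for each uncovered point. Before the last $\lT$ insert $\beta_J-\sum b(c)$ letters $\lR$. This is a command with $|J|$ ticks and $\beta_J$ reads.

\step{3}{The new procedures.}
Fix $(|J|,\alpha|_J,\beta_J)$. Partition the possible words $Y|_J$ according to the number of occurrences of each symbol, and according to whether the datum is good. Split each part into $O(n)$ \emph{cells} whose cardinalities are powers of two. This gives $n^{O(1)}$ cells, and all the words of a cell are equally likely. Identify a cell of cardinality $2^e$ with $\{0,1\}^e$.

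Introduce one procedure for each tuple $(|J|,\alpha|_J,\beta_J,\text{cell})$. It has this value of $e$, and $B(\zeta)$ is the program of Step 2 for the word $Y|_J$ numbered $\zeta$. Its name is $\mathtt1^k\mathtt0$ followed by a binary code of the tuple. Using a Shannon code for $\alpha|_J$, the rate of the lengths of the names is at most $H(\alpha)+O(\frac{\log n}n)$. Put $\omega=kA$ and $L=\lfloor(\omega+p+1)/4\rfloor+1$, where $p$ is the length of the longest body. The call word $c'_J$ is a command with $|J|$ ticks and $e+\beta_J$ reads.

The factor $\F'$ is generated by $\cS$ and the cells. So it is non-atomic, and $h(\F')\leq h(\cS)+O(\frac{\log n}n)\leq4^{-k}$.

\step{4}{The new bits.}
Let the first $e$ bits of $\zeta'_J$ be the number of $Y|_J$ in its cell. Given $\F'$, these bits are independent and fair. Together with $\F'$ they determine $Y$, so they generate $\F$.

There remain $\beta_J$ places to fill in each $\zeta'_J$. In the places read by a correct child, put the old bits of that block, in their order. The unused old bits and the empty places have the same rate, since both totals are $\bar b$, and their positions are $\F$-measurable. List them along the orbit and match them as opening and closing brackets. The unmatched items of the two kinds have equal rates. They cannot both have positive rate, since an unmatched opening bracket is never followed by an unmatched closing one. So almost surely every item is matched. Fill each empty place with its partner.

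The $\beta_J$ places now hold an $\F$-measurable rearrangement of the old bits, so their contents are independent and fair given $\F$. This proves (R1). From $\F'$ and the new bits we recover $\F$, then the rearrangement, and then the old bits. This proves (R2).

\step{5}{The estimates.}
We have $W'=W$ at every point of a correct child, except possibly the first point of a new block. So $\nu(W'\neq W)\leq\eta+\frac1n\leq\epsilon$.

The mean of $e$ is at most $|J|H(Y_0)\leq|J|h(\F)$, so $A$ has rate at most $\delta$. A good body has length at most $(\bar c+3\eta)|J|$, and takes at most $(\bar t+3\eta)|J|$ steps on average. A bad body has length and duration at most $(2+\bar b)|J|$. The bodies of one procedure are all good or all bad. So for small $\eta$ and large $n$, the rate of $p+1$ is at most $\bar c+\delta$, and the rate of the duration of the bodies is at most $\bar t+\delta$. The call word has length $L+A-1$, and the load takes at most $\omega+p+1$ steps. Therefore
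\[
\bar c'\leq\tfrac14(k\delta+\bar c+\delta)+\delta\leq\tfrac12\bar c+3k\delta,\qquad
\bar t'\leq\bar c'+(k\delta+\bar c+\delta)+(\bar t+\delta)\leq\bar t+2\bar c+7k\delta.\qedhere
\]
\end{proof}

\subsection{The limit trace}
Starting from the initial representation, apply Proposition \ref{compression} with $k=1,2,\dots$ and errors $\epsilon_k$. We index the resulting objects by $k$. The \emph{height} of a finite trace is its number of pushes minus its number of pops.

\begin{prop}\label{limit}
For a suitable choice of $(\epsilon_k)$, the words $W_k(x)$ are eventually equal to a word $W(x)$ for a.e.\ $x$, and $\int|W|\,d\nu<\infty$. The \emph{limit trace} $\cdots W(T^{-1}x)W(x)W(Tx)\cdots$ has the following properties:
\begin{enumerate}
\item The process $(W\circ T^n)_{n\in\Z}$ generates the $\sigma$-algebra of $X$.
\item The rate of each finite word is the limit of its rates in the representations.
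\item Pushes and pops have equal rates, and reads have rate $h$. If $h>0$, then the bits read from a typical read onwards are independent and fair.
\item Almost surely, the heights of $W(x)\cdots W(T^nx)$, $n\geq0$, are unbounded below.
\end{enumerate}
\end{prop}

\begin{proof}
Whatever the $\epsilon_k$ are, Proposition \ref{compression} gives $\sum_k\bar c_k<\infty$, and it bounds $\bar t_k-\bar t_{k-1}$ from above by a summable sequence. Take $\epsilon_k\leq2^{-k}$ so small that the integral of $|W_{k-1}|$ over $\{W_k\neq W_{k-1}\}$ is at most $2^{-k}$. The integral of $|W_k|$ over the same set is then at most $\bar t_k-\bar t_{k-1}+2^{-k}$. So $W_k$ is eventually constant a.e., and $|W_k|\to|W|$ in $L^1$. This gives (2).

In the $k$-th representation the rate of pops exceeds the rate of pushes by $\bar c_k$, which tends to $0$. The rate of reads is $\bar b_k$, which tends to $h$ by \eqref{entropySplit}. By (R1), the reads which begin a given string of $l$ bits have rate $2^{-l}\bar b_k$. In the limit trace their rate is therefore at most $2^{-l}h$, and summing over the strings shows that equality holds. This gives (3).

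Let $E_1,E_2,\dots$ be a dense sequence of measurable sets. For $k\geq1$, the $k$-th trace displays the names of its commands and all its bits, so it generates. Its height tends to $-\infty$, as $\bar c_k>0$. Hence there is $M_k$ with two properties. The sets $E_1,\dots,E_k$ are approximated up to $2^{-k}$ by events depending on $(W_k\circ T^n)_{|n|\leq M_k}$. With probability at least $1-2^{-k}$, the height of $W_k(x)\cdots W_k(T^nx)$ is below $-k$ for some $n\leq M_k$. Choose the later errors with $(2M_k+1)\sum_{j>k}\epsilon_j<2^{-k}$. Then both properties hold for $W$, with error $2^{1-k}$. This gives (1) and (4).
\end{proof}

Let $\widehat\nu$ be the shift invariant probability on two-sided sequences of symbols determined by the limit trace. By (1), it is the Kakutani tower over $(X,T,\nu)$ with height function $|W|$. In particular it is ergodic.

\subsection{Booting}
We add procedures which produce the statistics of $\widehat\nu$ from a finite program. They serve only to attract the volume.

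By the ergodic theorem and Proposition \ref{limit}(2), we can choose a concatenation $\Pi_k$ of consecutive commands of the $k$-th representation so that the following holds as $k\to\infty$. We have $|\Pi_k|/n(\Pi_k)\to0$, and for every word, its expected number of occurrences in the trace of $\Pi_k$, divided by $n(\Pi_k)$, tends to its rate in the limit trace. Let $k(i)\to\infty$ so slowly that $\Pi_{k(i)}$ takes at most $\log i$ steps on every input, for all $i\geq i_0$.

Put $K_i=\lceil i^{1/10}\rceil$. Let $K_i'=K_i$ if $h=0$, and $K_i'=0$ if $h>0$. The $i$-th \emph{boot procedure} has as its name $\mathtt0$ followed by the binary digits of $i$. It has $e=1$, $\omega=K_i$, $L=10K_i$, and bodies
\[
B_i(\zeta)=\lP^{K_i'}\ \big(\Pi_{k(i)}\big)^{\lfloor K_i/|\Pi_{k(i)}|\rfloor}\ \lR^{2K_i'}\ \lT^{\zeta}\ c_{i+1},\qquad\zeta\in\{0,1\},
\]
where $c_i$ denotes its call word. Condition \eqref{padding} holds if $i_0$ is large. The list of procedures is now complete, and
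\begin{equation}\label{flat}
\omega/A\to\infty\quad\text{along the list of all procedures.}
\end{equation}

The execution of $c_i$ never ends; we call its trace a \emph{boot trace}. Its \emph{stage} $i$ lasts from the beginning of $c_i$ to the beginning of $c_{i+1}$, and takes between $K_i$ and $O(K_i\log i)$ steps. Each stage consumes a fixed number of bits of the original input, so the stages are independent. The first of these bits is the \emph{delay bit} $\zeta$. The number of ticks in the stage is a constant plus $\zeta$.

\begin{definition}
A sequence or a path $(q_t)_{t\geq0}$ in a compact metric space is \emph{$\gamma$-equidistributed} for a measure $\lambda$ if its empirical measures on the intervals $[t,t+l]$ tend to $\lambda$ whenever $t\to\infty$ and $\liminf l/t^\gamma>0$.
\end{definition}

This implies that the empirical measures on $[0,t]$ also tend to $\lambda$.

\begin{lemma}\label{bootTrace}
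For a.e.\ input, the shifts of a boot trace are $\frac15$-equidistributed for the one-sided marginal of $\widehat\nu$.
\end{lemma}

\begin{proof}
In stage $i$, only $O(K_i)$ steps lie outside the copies of $\Pi_{k(i)}$. This is negligible compared with the number of ticks, since $|\Pi_k|/n(\Pi_k)\to0$. So for each word, the expected number of its occurrences per tick in stage $i$ tends to its rate in the limit trace.

Consider any $j$ consecutive stages starting at stage $i$, with $i^{1/20}\leq j\leq i$. By Hoeffding's inequality, the number of occurrences in these stages deviates from its mean by more than $\epsilon jK_i$ with probability at most $2\exp(-c\epsilon^2j/\log^2i)$. These bounds are summable over $i$ and $j$, so the Borel--Cantelli lemma applies. Finally, at step $t$ we have $i=O(t^{10/11})$, and the stages have length $O(t^{1/11}\log t)$. So an interval of length comparable to $t^{1/5}$ consists of between $i^{1/20}$ and $i$ whole stages and a negligible remainder. Longer intervals are unions of such intervals.
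\end{proof}

\section{A smooth model of the machine}\label{smooth}

\subsection{A piecewise smooth map}
Let $Q=[-2,2]^4$, with coordinates $(\xi,u,v,w)$. The binary digits of $\xi$ will be the input stream. The base $100$ digits of $u$ will be the stack, the letters being numbered $1,\dots,7$. The coordinate $v$ holds a body while it is loaded, and $w$ records the past.

We divide $Q$ into finitely many open boxes, called \emph{pieces}, by successive cuts along coordinate hyperplanes. First cut out the box $\{-\frac12<\xi<\frac32,\ 0<u<1\}$, and cut it along $w=0$. Inside it we have the following pieces. Coordinates which are not mentioned are unchanged for now.
\begin{enumerate}
\item \emph{Run pieces}: $w<0$ and $d<100u<d+1$, with $1\leq d\leq7$. Here $u\mapsto100u-d$ and $v\mapsto100^{-4}v$. For the letter $\lP$, also $\xi\mapsto(\xi+1)/4$. The box of $\lR$ is cut further along $\xi=0,\frac12,1$. This gives the pieces $\lR_\zeta=\{\zeta<2\xi<\zeta+1\}$, $\zeta\in\{0,1\}$, on which also $\xi\mapsto2\xi-\zeta$.
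\item \emph{Load pieces}: $w>0$ and $|100v-d|<\frac14$, with $0\leq d\leq8$. For $d=0$ (wait), $v\mapsto100v$. For $1\leq d\leq7$ (push), $v\mapsto100v-d$ and $u\mapsto(u+d)/100$. For $d=8$ (end), $v\mapsto-\frac12+\frac1{10}(100v-8)$.
\end{enumerate}
All the other boxes are \emph{reset pieces}. On them, increasing affine maps send $\xi$ into $(0,1)$, send $u$ to the numbers whose expansion begins with $c_{i_0}$, and send $v$ into $I=(-0.525,-0.475)$. Note that the end piece also sends $v$ into $I$.

On each piece $a$ we then apply $w\mapsto g_a(w)$. The maps $g_a$ are increasing affine contractions with a common slope, and the intervals $g_a([-3,3])$ are disjoint. These intervals lie in $(1,2)$ for the pieces $\lC$, wait and push, and in $(-2,-1)$ for all the others. Finally we add $\Gamma(w)$ to $v$, where $w$ is the new value and $\Gamma$ is defined next. The resulting map is called $F$.

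For a procedure and $\zeta\in\{0,1\}^e$, its \emph{key} is the word $y=\lN\,\mathrm{name}\,\lR_{\zeta_1}\cdots\lR_{\zeta_e}\,\lC$, of length $A$. Let $g_y$ be the composition of the maps $g_a$ along $y$, in the order of execution. Let $\gamma_y=\sum_{i\geq1}d_i100^{-i}$, where the digits $d_i$ are $\omega$ zeros, then $B(\zeta)$ in reverse, then $8$, and then zeros. Fix a smooth function $0\leq\chi_0\leq1$ which equals $1$ on $[-2,2]$ and is supported in $(-3,3)$. Set
\[
\Gamma=\sum_y\gamma_y\cdot\chi_0\circ g_y^{-1}.
\]
No key is a suffix of another, so the terms have disjoint supports. The $C^r$ norm of a term is at most $C_r^A100^{-\omega}$, which tends to $0$ for each $r$ by \eqref{flat}. Hence $\Gamma$ is $C^\infty$, and $0\leq\Gamma\leq\frac8{99}$.

Thus $F$ extends from each piece to an orientation preserving $C^\infty$ embedding of its closure into $\mathrm{int}\,Q$, and these embeddings have disjoint images.

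\begin{lemma}\label{calls}
Suppose that an $F$-orbit passes through an end or a reset piece, and then through exactly $L'$ run pieces, the last of which is $\lC$. If its itinerary now ends with a key for which $\omega+|B(\zeta)|+1<4L'$, then it goes on to load $B(\zeta)$ exactly as the machine does, with $|100v-d|<0.1$ at each step of the load. Otherwise it enters a reset piece before any further end or run piece.
\end{lemma}

\begin{proof}
Keys contain no end or reset symbol. So the known itinerary either ends with a key $y$, and then $\Gamma(w)=\gamma_y$, or it disagrees with every key, and then $\Gamma(w)=0$. Also $\Gamma(w)=0$ after every symbol other than $\lC$. So after the step $\lC$ we have $v=\sum_id_i100^{-i}+100^{-4L'}\rho$ with $\rho\in I$, where all $d_i=0$ in the second case. At the $i$-th load step, as long as there has been no end,
\[
100v=d_i+\sum_{j>i}d_j100^{i-j}+100^{i-4L'}\rho .
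\]
The middle term lies in $[0,\frac8{99}]$. For $i<4L'$ we get $|100v-d_i|<0.1$. For $i=4L'$ we get $-0.525<100v-d_i<-0.39$, and the point is in a reset piece.
\end{proof}

By \eqref{padding}, $F$ therefore executes programs correctly, provided that $0<\xi<1$ and that the orbit has passed an end or a reset. Between two consecutive ends, the product of the slopes $\partial v'/\partial v$ is at most $10^{-3}$, and all run steps contract $v$. Hence
\begin{equation}\label{vcontracts}
\text{the logarithm of the slope of $v$ has negative mean with respect to $\widehat\nu$.}
\end{equation}

\subsection{The invariant measure of the map}
For a two-sided trace $\mathbf a=(a_j)$, let $Z_n(\mathbf a)$ be the set of points $F^n(p)$ such that $p$ has the itinerary $a_{-n}\cdots a_n$. If $h=0$, we also require $|\xi-\frac13|\leq\frac1n$.

\begin{lemma}\label{coding}
For $\widehat\nu$-a.e.\ $\mathbf a$, the sets $Z_n(\mathbf a)$ are non-empty and shrink to a point $p(\mathbf a)$ of the piece $a_0$. The map $p$ conjugates the shift to $F$. The point $p(\mathbf a)$ is at a distance bounded below from the cuts which define its piece, except for the cuts $\xi=0,\frac12,1$ in the case of a read.
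\end{lemma}

\begin{proof}
Each finite word of $\mathbf a$ occurs in the trace of a finite concatenation of commands. Let $u$ encode this program followed by infinitely many letters $\lN$, let $\xi$ encode the input (take $\xi=\frac13$ if $h=0$), and let $v,w$ be as after a reset. By Lemma \ref{calls}, the orbit of this point meets $Z_n(\mathbf a)$. Along this orbit all digits of $u$ lie in $\{1,\dots,7\}$, and $|w|>1$. With Lemma \ref{calls}, this gives the stated distance from the cuts.

It remains to see that the diameters tend to $0$. The past itinerary determines $w$, since the maps $g_a$ contract. It determines $v$ by \eqref{vcontracts}, since the value of $\Gamma$ at each call is determined by the preceding key. By Proposition \ref{limit}(4), every digit of $u$ is eventually popped, so the future determines $u$. If $h>0$, the future reads give the binary digits of $\xi$, and $\xi$ is a.s.\ not dyadic by Proposition \ref{limit}(3).
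\end{proof}

Put $\widehat\mu=p_*\widehat\nu$.

\subsection{A flow}

\begin{lemma}\label{flow}
There are a compact set $K\subset\R^5$, a $C^\infty$ vector field $V$ near $K$ with flow $\phi$, and a copy of $Q$ in $K$ transverse to $V$, such that:
\begin{enumerate}
\item $\phi^s(K)\subset K$ for $s\geq0$, and $\phi^{s}(K)\subset\mathrm{int}\,K$ for large $s$. The forward orbit of a.e.\ point of $K$ meets $Q$.
\item On each piece, the first return map to $Q$ is $F$. The return time $r$ is smooth there, is bounded below, and is at most $C+C\ln^+(1/\varrho)$, where $\varrho$ is the distance to the cuts which define the piece.
\item There is a smooth function $\eta:K\to\R/\Z$, vanishing on $Q$, with $\tau:=V\eta\geq0$. The integral of $\tau$ over one return is $1$ on the piece $\lT$, and $0$ on the other pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
For each cut take a block $[-1,1]^2\times[-3,3]^3\ni(x_1,x_2,x')$. On it let $\dot x_1=x_1$ and $\dot x_2=-x_2$, and let $x'$ follow a field which vanishes on $[-2,2]^3$ and points strictly inward on the boundary. Place the box which is to be cut in the face $\{x_2=1\}$, with $x_1$ equal to one fifth of the signed distance to the cut, and with $x'$ the other three coordinates. A point with $x_1\neq0$ leaves the block after time $\ln(1/|x_1|)$, at $(\operatorname{sgn}x_1,|x_1|,x')$. So the two halves of the box arrive in the interiors of the two exit faces, by affine maps. We identify $Q$ with the box placed in the block of the first cut.

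Embed the blocks disjointly in $\R^5$, with compatible orientations. From each exit face we lead a flow tube into the interior of the face $\{x_2=1\}$ of a block. If the corresponding half is to be cut again, the tube takes it to its position in the next block. If it is a piece, the tube takes it into $Q$ by the map $F$. In both cases we extend the prescribed embedding to the whole exit face, with image in a small neighborhood of the prescribed image, so that different tubes have disjoint ends. The tubes can be chosen disjoint, as thin neighborhoods of arcs in dimension five. Any orientation preserving holonomy can be produced along a tube, because any two orientation preserving embeddings of a cube in a ball of the same dimension are isotopic \cite[Chapter 8]{Hirsch}.

Let $K$ be the union of the blocks and the tubes. The field points into each block except on the exit faces, and each tube ends in the interior of a face. This gives the first part of (1). An orbit which misses $Q$ eventually lies in a set $\{x_1=0\}$, and such orbits fill a null set. Item (2) is clear from the construction. For (3), let $\eta$ increase from $0$ to $1$ along the last tube of the piece $\lT$, and let it vanish elsewhere.
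\end{proof}

By Proposition \ref{limit}(3), $\xi$ is uniformly distributed at the reads. So by Lemma \ref{coding}, $r\in L^1(\widehat\mu)$. Let $\lambda$ be the $\phi$-invariant probability obtained by suspending $\widehat\mu$. It is ergodic, and $\bar\tau:=\int\tau\,d\lambda>0$.

\section{The SRB measure}\label{srb}

\subsection{Restoring the time}
The time between two ticks of $\phi$ is irregular, and the isomorphism class of $T$ does not survive a general time change. We add a coordinate which remembers how late the orbit is, and we speed up the orbits that are late.

Fix $0<\kappa<\bar\tau$. Along the flow $\phi$, let $z\in\mathbb P^1=\R\cup\{\infty\}$ solve
\begin{equation}\label{clock}
\frac{dz}{ds}=1+(\kappa-\tau)z .
\end{equation}
This is a smooth vector field on $K\times\mathbb P^1$. Its finite solutions are
\begin{equation}\label{clockSol}
z(s)=z(s_1)\,e^{-\int_{s_1}^s(\tau-\kappa)}+\int_{s_1}^se^{-\int_{s'}^s(\tau-\kappa)}\,ds' .
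\end{equation}
Let $z_0=1/(1+\max\tau)$. The arc $[z_0,\infty]$ is forward invariant. Over $\lambda$-a.e.\ orbit, letting $s_1\to-\infty$ in the last integral defines an invariant graph $z_*\in(z_0,\infty)$. This graph attracts all finite solutions.

Choose a smooth positive function $\sigma$ on $\mathbb P^1$ with $\sigma(z)=\kappa+1/z$ on $[z_0,\infty]$. Divide the vector field by $\sigma$. Call the result $\widetilde V$ and its flow $\psi^t$, so that $dt=\sigma\,ds$. By \eqref{clock}, $\frac d{ds}\ln z=\sigma-\tau$ on $[z_0,\infty)$. Therefore the function
\[
\theta=\eta+\ln z\in\R/\Z
\]
satisfies
\begin{equation}\label{phase}
\widetilde V\theta=1\qquad\text{on }K\times[z_0,\infty).
\end{equation}
Let $\widetilde\lambda$ be the lift of $\lambda$ to the graph of $z_*$, multiplied by $\sigma$ and normalized. It is $\psi$-invariant.

\subsection{The diffeomorphism}
Since $\R^5\times\mathbb P^1$ embeds in $\R^6$, we can place $K\times\mathbb P^1\times\mathbb B^{\dim M-6}$ in a chart of $M$. On the last factor we use the field $\dot x=-x$, and we omit that factor from the notation.

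By Lemma \ref{flow}(1), the maximal invariant set $\Lambda$ in this region is an attractor. It has a smooth Lyapunov function \cite{Wilson}. So there is a compact neighborhood $U$ of $\Lambda$ in the interior of the region, with a smooth boundary on which $\widetilde V$ points strictly inward.

\begin{lemma}\label{extend}
The field $\widetilde V|_U$ extends to a $C^\infty$ vector field on $M$ for which a.e.\ orbit enters $U$.
\end{lemma}

\begin{proof}
Start with any extension. Choose a smooth density on $M$ which grows so fast along the flow near $\partial U$ that $\operatorname{div}\widetilde V>0$ there. Let $D$ be a component of $M\setminus\mathrm{int}\,U$. The flux out of $D$ is positive. So there is a smooth function $\rho>0$ on $D$ which equals $\operatorname{div}\widetilde V$ near $\partial D$ and has the same integral. The difference $\rho-\operatorname{div}\widetilde V$ has zero integral and compact support in the connected manifold $\mathrm{int}\,D$. Hence it is the divergence of a compactly supported field, which we add to $\widetilde V$. Now the set of points which stay in $D$ for time $t$ has measure $O(e^{-t\min\rho})$.
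\end{proof}

From now on $\psi$ denotes the extended flow. Take a large number $Z$. Let $0\leq\chi\leq1$ be smooth, compactly supported in $\mathrm{int}\,U\cap\{0<z<\infty\}$, and equal to $1$ near $\Lambda\cap\{z_0\leq z\leq Z\}$. For a small $\epsilon_0>0$ define
\begin{equation}\label{fdef}
f(q)=\psi^{\,1-\epsilon_0\chi(q)\sin2\pi\theta(q)}(q).
\end{equation}
This is a $C^\infty$ diffeomorphism of $M$, since it is $C^1$-close to $\psi^1$. On $U\cap\{z_0\leq z<\infty\}$, \eqref{phase} gives
\begin{equation}\label{lock}
\theta\circ f=\theta-\epsilon_0\chi\sin2\pi\theta .
\end{equation}
In particular, $f=\psi^1$ on the part of this set where $\theta=0$, and that part is forward invariant.

\subsection{Isomorphism and the entropy formula}
Let $x\in X$ be typical. Index its limit trace $\mathbf a$ so that tick $0$ is the step $a_{-1}$. Consider the two-sided orbit of $p(\mathbf a)$, lifted to the graph of $z_*$; it lies in $\Lambda$. Along this orbit lift $\eta$ to a real function $\eta_x$ which vanishes at $p(\mathbf a)$. By \eqref{phase}, $\eta_x+\ln z$ increases with unit speed under $\psi$. Let $\Phi(x)$ be the unique point of the orbit where it vanishes, and put $\mu=\Phi_*\nu$.

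\begin{proof}[Proof of Theorem \ref{main}(1)]
The points $x$ and $Tx$ give the same orbit, and $\eta_{Tx}=\eta_x-1$. So $\Phi(Tx)=\psi^1(\Phi(x))=f(\Phi(x))$. The point $\Phi(x)$ determines its orbit, and hence the trace up to a shift. It also determines $\eta_x$, because $\eta_x=-\ln z$ at $\Phi(x)$. This locates tick $0$. So $\Phi(x)$ determines $(W(T^nx))_{n\in\Z}$, which determines $x$ by Proposition \ref{limit}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
At $\mu$-a.e.\ point, \eqref{fdef} shows that $df$ preserves the line $\R\widetilde V$, and sends $\widetilde V$ to $(1-2\pi\epsilon_0\chi)\widetilde V$. The exponent along this line is therefore non-positive. On the quotient $TM/\R\widetilde V$, the derivative $df$ acts as $d\psi^1$. So the remaining exponents can be computed from the return map of $\psi$ to $Q\times\mathbb P^1$. By \eqref{phase}, the mean $\psi$-time per tick is $1$, so these exponents are growth rates per tick.

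The derivative of the return map is triangular: $v'$ depends on $v$ and $w$, the new value of $z$ depends on all the coordinates, and each of $\xi',u',w'$ depends only on itself. Its norm and the norm of its inverse are at most $e^{Cr}$, and $r$ is integrable. So the exponents are the growth rates of the diagonal entries. These are as follows.
\begin{itemize}
\item For $\xi$ it is the rate of reads, which is $h$ by Proposition \ref{limit}(3).
\item For $u$ it is $0$, since pushes and pops have equal rates.
\item For $v$ it is negative by \eqref{vcontracts}.
\item For $w$, and for the omitted coordinates, it is negative by construction.
\item For $z$ it is negative by \eqref{clockSol}, since $\kappa<\bar\tau$.
\end{itemize}
Hence $\sum\chi^+(\mu)=h$, and $h=h_\mu(f)$ by part (1).
\end{proof}

\noindent\textbf{Remark:} When $h>0$, the stack is the only direction with exponent zero. By \cite{Led}, such a direction is unavoidable unless $T$ is Bernoulli up to a finite period.

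\section{Convergence of the volume}\label{volume}

\subsection{Almost every point boots}
Call $p\in Q$ a \emph{boot point} if it lies on an orbit which has already passed through an end or a reset piece, if $w<0$ and $0<\xi<1$, and if the expansion of $u$ begins with some $c_i$. By Lemma \ref{calls}, the itinerary of a typical boot point is the boot trace of $c_i$ whose input is the binary expansion of $\xi$. The rest of the expansion of $u$ is never popped.

\begin{lemma}\label{boots}
Almost every point of $Q$ has an $F$-iterate which is a boot point.
\end{lemma}

\begin{proof}
The map $F$ is non-singular, so we may assume that the orbit avoids the cuts. The image of a reset piece consists of boot points, so we may also assume that the orbit never resets. An infinite sequence of run steps confines $u$ to a null Cantor set, and an infinite load does the same for $v$. So a.e.\ such orbit passes through the end piece. For a.e.\ orbit, the expansion of $u$ at that moment contains a digit outside $\{1,\dots,7\}$.

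From then on, by Lemma \ref{calls}, each letter $\lC$ causes the exact load of some body. If this is the body of a boot procedure, its execution leads to a boot point. Any other body is a command, so it is executed in finite time and leaves the stack below it unchanged. Hence, if no boot procedure were called, the stack would be popped down to an illegal digit. The orbit would then reset, a contradiction.
\end{proof}

\subsection{Physicality}

\begin{lemma}\label{flowEq}
For a.e.\ boot point $p$, the path $\phi^s(p)$ is $\frac15$-equidistributed for $\lambda$. Moreover $r(F^jp)=O(\log j)$.
\end{lemma}

\begin{proof}
By Lemmas \ref{bootTrace} and \ref{coding}, the sequence $F^j(p)$ is $\frac15$-equidistributed for $\widehat\mu$. When $h=0$, we use here that the letters $\lP$ keep $\xi$ within $4^{-K_i}$ of $\frac13$ while the copies of $\Pi_{k(i)}$ are executed.

For $g\in C(K)$, the function $\int_0^{r}g\circ\phi^s\,ds$ on $Q$ is continuous $\widehat\mu$-a.e., and is bounded by $\|g\|_\infty r$. So it suffices to show that $r$ is uniformly integrable along the intervals in question.

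The two leading digits of $u$ are letters, except when $u$ takes one of finitely many values determined by the part of the stack which is never popped. With Lemma \ref{calls}, this keeps the orbit away from the cuts, except for the cuts $\xi=0,\frac12,1$ at reads. At a read we have $r\leq C(1+R)$, where $R$ is the length of the run of equal bits which starts at the second bit of the stream.

Almost surely, the runs among the first $t$ input bits have length at most $2\log t$ for large $t$. This gives the last assertion. When $h=0$ it also finishes the proof, since only boundedly many reads in each stage have $R>2$. When $h>0$, truncate $R$ at $2\log t$, and apply Hoeffding's inequality to the positions in each residue class modulo $\lceil2\log t\rceil+2$. By the Borel--Cantelli lemma, the following holds almost surely for each $R_0$ and all large $t$. The sum of $R\mathbf 1_{\{R>R_0\}}$ over any $\lceil t^{1/6}\rceil$ consecutive positions among the first $t$ is at most $\epsilon(R_0)t^{1/6}$, where $\epsilon(R_0)\to0$ as $R_0\to\infty$. This is the required uniform integrability.
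\end{proof}

\begin{prop}\label{physical}
For $m$-a.e.\ $q\in M$, the sequence $f^n(q)$ is $\frac14$-equidistributed for $\mu$. In particular Theorem \ref{main}(3) holds.
\end{prop}

\begin{proof}
The $f$-orbit of $q$ lies on its $\psi$-orbit, with time steps between $\frac12$ and $2$. By Lemmas \ref{extend}, \ref{flow} and \ref{boots}, we may assume that this orbit starts in $U$, with $z$ finite, over a boot point which satisfies Lemma \ref{flowEq}.

\step{1}{The $\psi$-orbit is $\frac14$-equidistributed for $\widetilde\lambda$.}
For large $s$ and all $s'\leq s-s^{1/5}$, Lemma \ref{flowEq} gives $\int_{s'}^s(\tau-\kappa)\geq\frac12(\bar\tau-\kappa)(s-s')$. So by \eqref{clockSol},
\begin{equation}\label{zbound}
z_0<z(s)\leq e^{Cs^{1/5}}\qquad\text{for large }s .
\end{equation}
Let $\lambda'$ be a limit of empirical measures, in the time $s$, on intervals of length comparable to $s^{1/4}$. It is invariant and projects to $\lambda$. Since $z_*$ attracts all finite solutions, $\lambda'$ is a convex combination of the lifts of $\lambda$ to the graphs $z=z_*$ and $z=\infty$.

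The bounded continuous function $1/z+\kappa-\tau$ is the derivative of $\ln z$. By \eqref{zbound}, its $\lambda'$-integral is $0$. Its integral over the first lift is $0$ by recurrence, and its integral over the second is $\kappa-\bar\tau<0$. So $\lambda'$ is the first lift. Changing time by $\sigma$ proves the claim.

\step{2}{The phase locks.}
Replacing $q$ by an iterate, we may assume $z_0<z<\infty$. Discarding a null set, we may assume $\theta(q)\neq\frac12$. Let $\theta_0\in(-\frac12,\frac12)$ represent $\theta(q)$. If $Z$ was chosen large enough, then by Step 1 the $\psi$-orbit contains infinitely many segments of duration $2$ on which $\chi=1$. So $\chi(f^nq)=1$ infinitely often. By \eqref{lock}, $\theta(f^nq)$ tends monotonically to $0$, and by \eqref{phase},
\begin{equation}\label{times}
f^n(q)=\psi^{\,n-\theta_0+o(1)}(q).
\end{equation}

\step{3}{Identification of the limit.}
Let $\mu'$ be a limit of empirical measures of $f^n(q)$ on intervals of length comparable to $n^{1/4}$. It is $f$-invariant. By Step 1 and \eqref{times}, $\int_0^1\psi^t_*\mu'\,dt=\widetilde\lambda$. So $z<\infty$ $\mu'$-a.e., and then $\theta=0$ $\mu'$-a.e.\ by Step 2.

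Let $X_0\subset X$ be an invariant set of full measure such that $\Phi(x)$ is $\mu$-generic for $x\in X_0$. The $\psi$-invariant set $\bigcup_t\psi^t\Phi(X_0)$ carries $\widetilde\lambda$, and hence it carries $\mu'$. Its intersection with $\{\theta=0\}$ is $\Phi(X_0)$. So $\mu'$-a.e.\ point is $\mu$-generic, and $\mu'=\mu$.
\end{proof}

\subsection{Convergence without averaging}
The system $T$ need not be mixing, so Proposition \ref{physical} does not by itself give the convergence of $m\circ f^{-n}$. The delay bits provide the missing averaging in time.

\begin{proof}[Proof of Theorem \ref{main}(4)]
Fix $g\in C(M)$. Almost every $f$-orbit visits a point $q=\psi^t(p,z)$, where $p$ is a boot point, $z_0<z<\infty$, $(p,z)\in\mathrm{int}\,U$, and $0<t\leq2$. Decompose $m'$ according to the time of the first such visit and the index $i$ of the boot point. It then suffices to treat a random point $q$ of this form, with $i$ fixed and with $(p,z,t)$ absolutely continuous.

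\step{1}{Resampling the delay bits.}
For large $n$, consider the stages with indices in $[n^{3/4},2n^{3/4}]$. Their delay bits are certain binary digits of $\xi(p)$, at positions which are not random and tend to infinity with $n$. Replace these digits by new independent fair bits, and leave everything else unchanged. Call the resulting point $q'$. Let $D$ and $D'$ be the sums of the old and the new bits.

An integrable density is approximated in $L^1$ by densities which depend on $\xi$ only through finitely many digits. So the laws of $q'$ and $q$ are $o(1)$ apart in total variation. In particular, outside an event of arbitrarily small probability, both points satisfy the estimates of the previous subsection with constants independent of $n$. Also $\theta(q')=\theta(q)=\ln z+t$.

\step{2}{$d\big(f^n(q'),f^{n+D-D'}(q)\big)\to0$ in probability.}
The resampled stages are over after $o(n)$ steps. From then on the two $F$-orbits have the same itinerary and the same coordinates $\xi$ and $u$. Their coordinates $w$ and $v$ approach each other exponentially, by \eqref{vcontracts} and Lemma \ref{bootTrace}. During the first $O(n)$ steps the return times are $O(\log n)$. So the flow over one return, and the return time as a function of $(v,w)$, have Lipschitz constants $n^{O(1)}$.

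Therefore, after a constant shift of the parameter $s$, the two $\phi$-orbits are $e^{-cn}$-close, for some $c>0$, on the range which corresponds to $\psi$-times in $[\frac n2,2n]$. By \eqref{clockSol} and \eqref{zbound}, the ratio of their coordinates $z$ tends to $1$ on the range which corresponds to $[\frac{3n}4,2n]$. On this range the lift of $\eta$ along the orbit of $q'$ exceeds the lift along the orbit of $q$ by $D'-D+o(1)$, since that is the difference in the numbers of ticks.

By \eqref{phase}, the sum of the lift of $\eta$ and $\ln z$ equals the $\psi$-time plus a constant, and the constant is the same for both orbits. So $d(\psi^{t'+D'-D}q',\psi^{t'}q)\to0$, uniformly for $|t'-n|\leq\frac n{10}$. The claim follows from \eqref{times}, in which $\theta_0$ is the same for both points.

\step{3}{Conclusion.}
By Steps 1 and 2,
\[
\mathbb E\,g(f^nq)=\mathbb E\,g(f^nq')+o(1)=\mathbb E\,g\big(f^{n+D-D'}q\big)+o(1).
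\]
Given $q$, the variable $D'$ is binomial, with standard deviation comparable to $n^{3/8}$. Its law changes by $o(1)$ in total variation when we add to it an independent integer which is uniform in $[0,n^{1/4}]$. So the conditional expectation of $g(f^{n+D-D'}q)$ given $q$ is, up to $o(1)$, an average of Birkhoff averages of $g$ along the orbit of $q$. These are taken over intervals of length about $n^{1/4}$, located at times $n+o(n)$. By Proposition \ref{physical} they tend to $\int g\,d\mu$, uniformly, for a.e.\ $q$. By dominated convergence, $\mathbb E\,g(f^nq)\to\int g\,d\mu$.
\end{proof}

\noindent\textbf{Remark:} The construction gives no rate in \eqref{volmix}. By \cite{Mal}, the rate cannot be exponential unless $T$ is Bernoulli.

\begin{thebibliography}{BORH23}

\bibitem[AK70]{AK}
D.~V. Anosov and A.~B. Katok.
\newblock New examples in smooth ergodic theory. Ergodic diffeomorphisms.
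\newblock {\em Trans. Moscow Math. Soc.}, 23:1--35, 1970.

\bibitem[Alp79]{Alpern}
S.~Alpern.
\newblock Generic properties of measure preserving homeomorphisms.
\newblock In {\em Ergodic Theory}, volume 729 of {\em Lecture Notes in Mathematics}, pages 16--27. Springer, 1979.

\bibitem[Aus18]{Austin}
T.~Austin.
\newblock Measure concentration and the weak Pinsker property.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 128:1--119, 2018.

\bibitem[BB23]{BB}
P.~Berger and S.~Biebler.
\newblock Emergence of wandering stable components.
\newblock {\em J. Amer. Math. Soc.}, 36:397--482, 2023.

\bibitem[BORH23]{BORH}
S.~Ben~Ovadia and F.~Rodriguez-Hertz.
\newblock Exponentially fast volume limits.
\newblock arXiv:2308.03910, 2023.

\bibitem[CV01]{CV}
E.~Colli and E.~Vargas.
\newblock Non-trivial wandering domains and homoclinic bifurcations.
\newblock {\em Ergodic Theory Dynam. Systems}, 21:1657--1681, 2001.

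\bibitem[Den74]{Denker}
M.~Denker.
\newblock Finite generators for ergodic, measure-preserving transformations.
\newblock {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 29:45--55, 1974.

\bibitem[DKRH24]{DKRH}
D.~Dolgopyat, A.~Kanigowski, and F.~Rodriguez-Hertz.
\newblock Exponential mixing implies Bernoulli.
\newblock {\em Ann. of Math. (2)}, 199, 2024. arXiv:2106.03147.

\bibitem[Eli72]{Elias}
P.~Elias.
\newblock The efficient construction of an unbiased random sequence.
\newblock {\em Ann. Math. Statist.}, 43:865--870, 1972.

\bibitem[FW22]{FW}
M.~Foreman and B.~Weiss.
\newblock Measure preserving diffeomorphisms of the torus are unclassifiable.
\newblock {\em J. Eur. Math. Soc.}, 24:2605--2690, 2022.

\bibitem[GW79]{GW}
J.~Guckenheimer and R.~F. Williams.
\newblock Structural stability of Lorenz attractors.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 50:59--72, 1979.

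\bibitem[Hir76]{Hirsch}
M.~W. Hirsch.
\newblock {\em Differential Topology}, volume 33 of {\em Graduate Texts in Mathematics}. Springer, 1976.

\bibitem[Kat80]{Katok}
A.~Katok.
\newblock Smooth non-Bernoulli $K$-automorphisms.
\newblock {\em Invent. Math.}, 61:291--299, 1980.

\bibitem[KNS24]{KNS}
S.~Kiriki, Y.~Nakano, and T.~Soma.
\newblock Pluripotency of wandering dynamics.
\newblock Preprint, 2024.

\bibitem[Kri70]{Kri}
W.~Krieger.
\newblock On entropy and generators of measure-preserving transformations.
\newblock {\em Trans. Amer. Math. Soc.}, 149:453--464, 1970.

\bibitem[Led84]{Led}
F.~Ledrappier.
\newblock Propri\'et\'es ergodiques des mesures de Sina\"{\i}.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 59:163--188, 1984.

\bibitem[LT77]{LT}
D.~A. Lind and J.-P. Thouvenot.
\newblock Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations.
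\newblock {\em Math. Systems Theory}, 11:275--282, 1977.

\bibitem[LY85]{LY}
F.~Ledrappier and L.-S. Young.
\newblock The metric entropy of diffeomorphisms. I.
\newblock {\em Ann. of Math. (2)}, 122:509--539, 1985.

\bibitem[Mal25]{Mal}
A.~Maldonado.
\newblock Exponentially mixing SRB measures are Bernoulli.
\newblock arXiv:2504.04044, 2025.

\bibitem[Moo91]{Moore}
C.~Moore.
\newblock Generalized shifts: unpredictability and undecidability in dynamical systems.
\newblock {\em Nonlinearity}, 4:199--230, 1991.

\bibitem[Orn70]{Orn70}
D.~Ornstein.
\newblock Bernoulli shifts with the same entropy are isomorphic.
\newblock {\em Advances in Math.}, 4:337--352, 1970.

\bibitem[Orn73]{Orn73}
D.~Ornstein.
\newblock A $K$-automorphism with no square root and Pinsker's conjecture.
\newblock {\em Advances in Math.}, 10:89--102, 1973.

\bibitem[Wil69]{Wilson}
F.~W. Wilson, Jr.
\newblock Smoothing derivatives of functions and applications.
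\newblock {\em Trans. Amer. Math. Soc.}, 139:413--428, 1969.

\end{thebibliography}

\end{document}
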